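\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\mathbb{R}^3}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tf}{\tilde f}
\newcommand{\tx}{\tilde x}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title[Supercritical Boltzmann equations]
{On the uniqueness for the spatially homogeneous Boltzmann equation beyond the scaling threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"older stability inequality between arbitrary finite energy measure solutions of the spatially homogeneous Boltzmann equation without cutoff, for a family of soft kernels $|v-v_*|^\gamma\sin^{-2-\nu}(\theta/2)$ with $\gamma+\nu\leq0$. Global well-posedness follows for every initial probability measure with finite energy. When $\gamma+\nu<0$, such data are supercritical, and so are data with finite entropy. This appears to be the first uniqueness theorem without cutoff that covers all of them in this regime. We need $|\gamma|$ to be small, and the very soft inverse power laws are not covered.

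The proof is by duality. An inequality of Li--Yau type shows that the collision frequency can be much larger than $1/t$ only inside isolated, long-lived clusters. In such a cluster, the dual solution is nearly a collision invariant.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Boltzmann equation}
The velocity distribution $f_t$ of a spatially homogeneous gas evolves according to
\begin{equation}\label{be}
\partial_tf_t(v)=\int_{\rd}dv_*\int_{\mathbb S^2}d\sigma\,B(|v-v_*|,\theta)\big[f_t(v')f_t(v'_*)-f_t(v)f_t(v_*)\big].
\end{equation}
Here $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$, $v'_*=v+v_*-v'$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. Mass, momentum and energy are conserved, and we normalize the mass to $1$.

\subsection{Assumptions on the collision kernel}
We use the model kernel
\begin{equation}\tag{{\bf A1}}
B(|v-v_*|,\theta)=\frac1{8\pi}|v-v_*|^\gamma\sin^{-2-\nu}(\theta/2),
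\end{equation}
and we suppose that, for some $m\geq1$,
\begin{equation}\tag{{\bf A2}$(m)$}
-1/4\leq\gamma<0,\qquad |\gamma|/m\leq\nu\leq|\gamma|.
\end{equation}
Thus $\xi=\sin(\theta/2)$ is distributed according to the infinite measure $\xi^{-1-\nu}d\xi$ on $(0,1)$, and $\gamma+\nu\leq0$.

\subsection{Goals, existing results and difficulties}
Weak solutions exist globally under the physical bounds alone, see Villani \cite{V}. The question is whether they are unique. For Maxwell molecules ($\gamma=0$) the answer is yes for all measures with finite energy, by Tanaka \cite{T} and Toscani--Villani \cite{TV}.

For soft potentials, Fournier--Gu\'erin \cite{FG} proved uniqueness among solutions such that
\begin{equation}\label{fg}
\int_0^T\sup_v\int|v-v_*|^\gamma f_t(dv_*)\,dt<\infty,
\end{equation}
and deduced local well-posedness in $L^p$ for $p>3/(3+\gamma)$. Moderate singularities are treated by Desvillettes--Mouhot \cite{DM}, Fournier--Mouhot \cite{FM} and Xu \cite{X}, and \cite{mod} deals with the range $\gamma+\nu\geq0$.

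The sign of $\gamma+\nu$ matters for the following reason. A cluster of mass $M$ and radius $r$ collides with itself at rate $Mr^\gamma$, while the rest of the gas disperses it at rate $r^{-\nu}$. If $\gamma+\nu<0$, the first rate may dominate as $r\to0$. The critical Lebesgue exponent is then $3/(3+\gamma+\nu)>1$, and mass, energy and entropy are all supercritical. In this regime, Imbert--Silvestre--Villani \cite{ISV}, after Guillen--Silvestre \cite{GS}, obtained global smooth solutions from bounded, decaying data. Alonso--Gervais--Lods \cite{AGL} proved conditional stability. For the very soft inverse power laws, Dong--Guo--Ji \cite{DGJ} proved well-posedness in negative Sobolev spaces, which are critical up to a logarithm when $\gamma\leq-2$. To our knowledge, no published result goes below the scaling for a non-cutoff kernel.

We show that, for an open set of exponents with $\gamma+\nu<0$, uniqueness holds in the same generality as for Maxwell molecules. No density, entropy or extra moment is required of the datum or of the solution. The line $\gamma+\nu=0$ is therefore not the boundary of well-posedness.

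The result has two limitations. The exponent $|\gamma|$ must be smaller than a constant that we do not compute, and the proof uses the exact angular function in {\bf (A1)}. In particular, we do not settle the problem for the very soft inverse power laws, for which $\gamma<-1$.

The main difficulty is that \eqref{fg} is not available, so that no Gronwall argument based on the collision frequency can work. Several of our tools are borrowed. The contraction at $\gamma=0$ is a dual form of Tanaka's. The dual linearized equation is used in the spirit of Norris \cite{N}. Proposition \ref{liyau} is modelled on the estimates of Aronson--B\'enilan \cite{AB} and Li--Yau \cite{LY}, and a modulus of continuity is propagated as in Kiselev--Nazarov--Volberg \cite{KNV}.

\subsection{Notation}
We set $g=|\gamma|$. We denote by $\cP_2$ the set of probability measures on $\rd$ with a finite second moment $m_2$, and by $C^2_\infty$ the set of $C^2$ functions with a bounded Hessian. Matrices carry the operator norm, and $\|\cdot\|$ is the supremum norm. For $\e\geq0$ we put
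\[
d=d(x,y)=(\e^2+|x-y|^2)^{1/2},\qquad \alpha=\alpha(x,y)=d^{-g}.
\]
The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $m$ and on the exponent $\varkappa$ of Theorem \ref{main}. They never depend on $g$, $\nu$, $\e$ or the solutions. From Section \ref{clusters} on, $g$ is small in terms of $m$ and $\varkappa$.

\subsection{Weak solutions}
For $\phi\in C^2_\infty$, and $x',y'$ the velocities produced by a collision of $x$ and $y$, let
\[
\cA\phi(x,y)=\frac1{8\pi}\int_{\mathbb S^2}\big[\phi(x')+\phi(y')-\phi(x)-\phi(y)\big]\sin^{-2-\nu}(\theta/2)\,d\sigma .
\]
Since $x'-x=y-y'$ has length $\xi|x-y|$, we have $|\cA\phi|\leq C\|D^2\phi\|\,|x-y|^2$.

\begin{defin}
Let $\e\geq0$. A measurable family $(f_t)$ in $\cP_2$, with $m_2(f_t)$ locally bounded, is an $\e$-solution if for all $\phi\in C^2_\infty$ and all $t$,
\begin{equation}\label{weak}
\int\phi\,df_t=\int\phi\,df_0+\frac12\int_0^tds\iint\alpha\,\cA\phi\;df_s\,df_s .
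\end{equation}
The integrand is set to $0$ on the diagonal. A weak solution to \eqref{be} is a $0$-solution.
\end{defin}

Such a family conserves momentum and energy, and is thus continuous for the Wasserstein distance $W_2$. By mollification, \eqref{weak} extends to bounded Lipschitz functions.

\subsection{A suitable distance}
For $f,\tf\in\cP_2$ with the same momentum, the Zolotarev distance \cite{Z} is
\[
Z(f,\tf)=\sup\Big\{\int\phi\,d(f-\tf):\ \phi\in C^2_\infty,\ \|D^2\phi\|\leq1\Big\}.
\]
We have $Z\leq(m_2(f)^{1/2}+m_2(\tf)^{1/2})W_2$. Conversely, convergence for $Z$ implies weak convergence and convergence of $m_2$, hence convergence for $W_2$.

\subsection{The main results}

\begin{theo}\label{main}
For all $m\geq1$ and $\varkappa\in(0,1)$ there is $g_0>0$ with the following property. Assume {\bf (A1)}, {\bf (A2}$(m)${\bf )} and $|\gamma|\leq g_0$. For each $T>0$ there is $C_T=C_T(m,\varkappa,\gamma)$ such that any two weak solutions on $[0,T]$ with the same momentum satisfy
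\[
\sup_{[0,T]}Z(f_t,\tf_t)\leq C_T\big(Z(f_0,\tf_0)+Z(f_0,\tf_0)^\varkappa\big).
\]
\end{theo}

Note that $C_T$ does not depend on the two solutions.

\begin{cor}\label{wp}
Under the same assumptions, each $f_0\in\cP_2$ is the initial datum of exactly one weak solution $(f_t)_{t\geq0}$, and $f_0\mapsto f_t$ is continuous for $W_2$. For $\e\in(0,1]$, the $\e$-solution $f^\e$ starting from $f_0$ satisfies
$\sup_{[0,T]}Z(f_t,f^\e_t)\leq C_T\,\e^{1+\varkappa+\gamma}$.
\end{cor}

Section \ref{prel} collects preliminary lemmas, and Section \ref{heur} describes the argument informally. Section \ref{clusters} studies how a solution can concentrate. Theorem \ref{main} is proved in Section \ref{dual} and Corollary \ref{wp} in Section \ref{appl}. The appendix contains the proofs omitted from Section \ref{prel}.

\section{Preliminaries}\label{prel}

We first write collisions as linear maps, chosen at a rate that does not depend on the direction of $x-y$. For $R\in SO(3)$, let $P=(I+R)/2$ and $Q=(I-R)/2$. Then $P^TP+Q^TQ=I$.

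\begin{lem}\label{rot}
There is a conjugation invariant measure $\Pi$ on $SO(3)$ such that, with $x'=Px+Qy$ and $y'=Qx+Py$,
\[
\cA\phi(x,y)=\int[\phi(x')+\phi(y')-\phi(x)-\phi(y)]\,d\Pi .
\]
Moreover $\Pi(|Q|\geq1/2)\leq C$, and $cS^{-1}dS\leq\Pi(|Q|\in dS)\leq CS^{-1-\nu}dS$ on $(0,1/2)$.
\end{lem}

For $n\geq4$, let $\Pi_n$ be the restriction of $\Pi$ to $\{|Q|\geq1/n\}$, and $\cA_n$ the corresponding operator. Let $\e>0$ and $H=D^2\phi$. We define $E(x,y)$ by
\begin{gather*}
D_x^2(\alpha\cA_n\phi)=\alpha\,\cM H+E,\\
\cM H(x,y)=\int\big[P^TH(x')P+Q^TH(y')Q-H(x)\big]d\Pi_n .
\end{gather*}
The points $x',y'$ lie in the closed ball $\cD(x,y)$ with diameter $[x,y]$. We set
\[
\omega(x,y)=\inf_{\mu\in\mathbb R}\ \sup_{\cD(x,y)}|H-\mu I|,\qquad A=H-\tfrac13(\operatorname{tr}H)I .
\]
Thus $\omega$ measures how far $\phi$ is from a collision invariant.

\begin{lem}\label{hess}
(i) $|E|\leq Cg\alpha\omega$.

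(ii) If $|x-\tx|\leq d/2$, then $|E(x,y)-E(\tx,y)|\leq Cg\alpha(|x-\tx|/d)^{1/2}\tilde\omega$. Here $\tilde\omega$ is defined like $\omega$, with the union of the balls $\cD(z,y)$, $z\in[x,\tx]$.

(iii) There is $c_n\in[c,C]$ such that
\[
\cM H(x,y)=\int[H(x')-H(x)]\,d\Pi_n-c_nA(x)+O\Big(\sup_{\cD(x,y)}|H-H(x)|\Big).
\]
The last two terms are $O(\omega)$.
\end{lem}

Let $f,\tf$ be two solutions, $\bar f=(f+\tf)/2$, $\tau>0$ and $\phi\in C^2_\infty$. The \emph{dual equation} is
\[
-\partial_t\phi_t(x)=\int\alpha\,\cA_n\phi_t(x,y)\,\bar f_t(dy),\qquad\phi_\tau=\phi .
\]
Its generator is bounded for the norm $|\phi(0)|+|\nabla\phi(0)|+\|D^2\phi\|$, so it is solved by Picard iteration. The Hessian $H_t=D^2\phi_t$ satisfies
\begin{equation}\label{Heq}
-\partial_tH_t(x)=\int[\alpha\,\cM H_t+E_t](x,y)\,\bar f_t(dy).
\end{equation}

We shall use the following maximum principle. Let the functions $t\mapsto U_t(i)$ be absolutely continuous, uniformly bounded above, and nonpositive at the final time. Put $U^*_t=\sup_{s\geq t}\sup_iU_s(i)^+$. If $-\partial_tU_t(i)$ is at most a fixed multiple of $U^*_t$ whenever $U_t(i)>0$, then $U\leq0$ by Gronwall's lemma. For us, $U$ is a linear expression in $H$ minus a barrier. As $\Pi_n$ is finite and $\alpha\leq\e^{-g}$, an excess $U^*$ over the barrier changes our estimates only by a multiple of $U^*$. It thus suffices to check that $-\partial_tU\leq0$ \emph{at a contact point}, that is, computing as if the barrier held everywhere, with equality at the point considered.

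\begin{lem}\label{crude}
(i) For all $\e\geq0$ and $f_0\in\cP_2$ there is a global $\e$-solution starting from $f_0$.

(ii) For $\e>0$ and $t\leq\tau$,
\begin{equation}\label{maxH}
\|H_t\|\leq\|H_\tau\|+Cg\int_t^\tau\sup_x\int\alpha\,\omega_s(x,y)\,\bar f_s(dy)\,ds .
\end{equation}
In particular $\|H_t\|\leq e^{C(\tau-t)\e^{-g}}\|H_\tau\|$.

(iii) Let $\e>0$. If $f,\tf$ are $\e$-solutions with the same momentum, then
\begin{equation}\label{duality}
\int\phi\,d(f_\tau-\tf_\tau)\leq Z(f_0,\tf_0)\limsup_{n}\|H_0\| .
\end{equation}
If $f$ is a weak solution and $\tf$ an $\e$-solution with $\tf_0=f_0$, then
\begin{equation}\label{consist}
Z(f_\tau,\tf_\tau)\leq C\tau\e^{2-g}e^{C\tau\e^{-g}} .
\end{equation}
\end{lem}

\begin{proof}
(i) For $\e>0$ and $\Pi_n$ in place of $\Pi$, Picard iteration in total variation gives a solution, which conserves energy. These solutions are tight and weakly equicontinuous. For compactly supported $\phi$, the integrands in \eqref{weak} are continuous, are $O(|x-y|^{2-g})$, and converge locally uniformly as $n\to\infty$ or $\e\to0$. We may therefore pass to the limit. General $\phi$ follow by truncation.

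(ii) Since $|Pe|^2+|Qe|^2=1$ for a unit vector $e$, we have $\pm\cM H(x,y)e\cdot e\leq0$ when $\pm H(x)e\cdot e=\|H\|$. We conclude with the maximum principle and Lemma \ref{hess}(i).

(iii) By symmetry of $\alpha\cA\phi$, the derivative of $\int\phi_t\,d(f_t-\tf_t)$ is $\iint\alpha(\cA-\cA_n)\phi_t\,d(f_t-\tf_t)\,d\bar f_t$. By (ii), this tends to $0$ as $n\to\infty$. If $f$ is a weak solution, there is the further term $\frac12\iint(|x-y|^{-g}-\alpha)\cA\phi_t\,df_t\,df_t$. It is $O(\e^{2-g}\|H_t\|)$, because $0\leq(|x-y|^{-g}-\alpha)|x-y|^2\leq\e^{2-g}$.
\end{proof}

For $\e>0$ the $\e$-solution is thus unique. We denote it by $S_tf_0$.

We now introduce the quantities that describe an $\e$-solution, $\e>0$, around a point $x$ at a scale $r>0$. For $u\geq0$, let
\[
\zeta=(1+u^2)^{-1/2},\quad\chi=u^2\zeta^3,\quad\psi=u^2\zeta^{2+g-\nu},\quad L=u^{-g}\frac{u^\nu-1}\nu\mathbf 1_{\{u>4\}} .
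\]
With $\bar\xi=(1-\xi^2)^{1/2}$, let
\[
\cK_pF(u)=\int_0^1\big[\bar\xi^pF(\bar\xi u)+\xi^pF(\xi u)-F(u)\big]\frac{d\xi}{\xi^{1+\nu}} .
\]
The operator $\cK_0$ describes collisions with a particle located at $x$. We write $\av F=r^{-g}\int F(d(x,y)/r)f_t(dy)$ and define, as functions of $(t,x,r)$,
\begin{gather*}
j=\av\zeta,\qquad a=\av\psi,\qquad q=\av\chi/j,\qquad\Lambda=\av L,\\
G_\chi=\av{u^{-g}\cK_0\chi},\qquad G_\psi=\av{u^{-g}\cK_0\psi}.
\end{gather*}
Roughly, $j$ is the rate of the jumps of size $r$ caused by the mass inside $B(x,r)$, and $a$ the rate of those caused by the mass outside. The number $q\in(0,1)$ is the local dimension $r\partial_r\log(r^gj)$.

\begin{lem}\label{oned}
For all $u>0$,
\begin{gather}
c\psi-C\chi\leq u^{-g}\cK_0\chi\leq C\psi,\qquad cL-C\psi\leq u^{-g}\cK_0\psi\leq C(\psi+L),\label{K1}\\
|u^{-g}\cK_0\chi-\cK_g\chi|\leq Cg\psi,\qquad|u^{-g}\cK_0\psi-\cK_{2g}\psi|\leq Cg(\psi+L),\label{K2}\\
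\int_0^1(1-\xi^\nu)\xi^g\chi(\xi u)\frac{d\xi}{\xi^{1+\nu}}\geq cgL(u).\label{K3}
\end{gather}
\end{lem}

\begin{lem}\label{evol}
Along an $\e$-solution,
\begin{gather*}
\partial_tq\geq G_\chi-C\sqrt q\,a,\qquad|\partial_tj|\leq Cj(a+\Lambda)+Ca^2,\\
\partial_ta\leq jG_\psi+Cj\sqrt q\,(a+\Lambda)+Ca^2 .
\end{gather*}
\end{lem}

We need two rougher estimates. For a pair $y_1,y_2$, let $u_i=d(x,y_i)/r$, numbered so that $u_1\leq u_2$. Let $\cC F=r^g\alpha(y_1,y_2)\cA F(y_1,y_2)$, where a function of $u$ is viewed as a function of $y$.

\begin{lem}\label{rough}
(i) Let $4g\leq\lambda\leq1$, $U=g^{-1/g}$ and
\[
k(u)=\min\{u^2,\ u^\lambda,\ U^\lambda(u/U)^{\nu-g}\}.
\]
Then $|\cC k|\leq C\lambda^{-1}k(u_2)\big[(1+u_1)^{-g}+g^{-1}(U+u_1)^{-g}\big]$.

(ii) Let $2g\leq\kappa\leq1$ and $\e\leq r$. Let $F$ be supported in $B(x,6r)$, with $|F|\leq1$ and $|F(y)-F(z)|\leq(|y-z|/r)^\kappa$. If $u_2\geq3$, then $|\cC F|\leq Cg^{-1}\zeta(u_1)\psi(u_2)$.
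\end{lem}

\section{An informal outline of the proof}\label{heur}

This section is only a guide. Let $J_t(x)=\int\alpha(x,y)f_t(dy)$ be the collision frequency. By \eqref{consist}, regularizing the kernel costs $\e^{2-g}$. It is therefore enough to bound the Lipschitz constant of $S_\tau$ by a small negative power of $\e$. Times $t\leq\e^g$ are harmless, so we can afford a growth $\|H_t\|\approx t^{-K}$ with $K$ of order $1/g$. In view of \eqref{maxH}, this takes care of all points where $tJ_t\leq g^{-3/2}$.

Consider a point where $tJ_t$ is larger. It lies close to a cluster whose particles have collided many times. Any mass around the cluster knocks particles out of it, and those knock out others. A cluster which is still concentrated must then have almost nothing around it. This is the content of Proposition \ref{liyau}. Such a cluster remains isolated until a time $t_1\gg t$.

At time $t_1$, the Hessian is smaller than our bound at time $t$ by the factor $(t/t_1)^K$. On $[t,t_1]$, little enters from the outside. The collisions inside the cluster are very many, but they contract a H\"older seminorm of $H$ and they damp its traceless part. These two effects are of order $1$ and absorb the errors of order $g$. Hence $\omega$ is so small in the cluster that the size of $J_t$ does not matter.

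\section{The structure of concentrated solutions}\label{clusters}

In this section $\e>0$ and $f$ is a global $\e$-solution.

\begin{prop}\label{liyau}
There is $\eta=\eta(m)\in(0,1)$ such that, for all $t>0$, $x\in\rd$ and $r>0$,
\[
q\Big(j+\frac1{gt}\Big)+\sqrt q\,a>\eta a .
\]
\end{prop}

\begin{proof}
Fix $x$. Put $\bar\jmath=j+1/(gt)$ and $\cN=q\bar\jmath-(\eta-\sqrt q)a$. We have $q\geq\e^2/(\e^2+r^2)$ and $a\leq r^{-2-g}\int d^2\,df_t$. So, on a bounded time interval, $\cN>0$ for $r$ small, for $r$ large, and for $t$ small. If the claim fails, there is thus a first time $t$ at which $\cN$ vanishes for some $r$. At this time, $\cN\geq0$ for all radii, and $\partial_t\cN\leq0$ at the radius $r$. All quantities below are evaluated at $(t,r)$ unless another radius is shown. Set
\[
\iota=j/\bar\jmath,\qquad\vartheta=qj/a=(\eta-\sqrt q)\iota\in(0,\eta\iota).
\]

{\it Step 1.} We claim that for $\xi\in(0,1]$,
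\begin{equation}\label{upstream}
\big[1-\iota(1-\xi^\nu)\big]\,\xi^g\av{\chi(\xi\,\cdot)}\geq\vartheta\,\xi^{2g}\av{\psi(\xi\,\cdot)},
\end{equation}
with equality for $\xi=1$. Let $\tilde q=\av{\chi(\xi\,\cdot)}/j$. Then $q(r/\xi)\leq\tilde q$ and $q(r/\xi)j(r/\xi)=\xi^g\tilde qj$. Hence $\cN(r/\xi)\geq0$ gives
\[
\tilde q\,\bar\jmath\,[1-\iota(1-\xi^g)]\geq(\eta-\sqrt{\tilde q})\,a(r/\xi).
\]
If $\tilde q\leq q$, it follows that $\tilde q\,[1-\iota(1-\xi^g)]\geq q\,a(r/\xi)/a$. If $\tilde q\geq q$, then $\tilde q\xi^\nu\geq q\,a(r/\xi)/a$, because $u^{g-\nu}\psi$ is nondecreasing. Both $1-\iota(1-\xi^g)$ and $\xi^\nu$ are at most $1-\iota(1-\xi^\nu)$. Since $a(r/\xi)=\xi^g\av{\psi(\xi\,\cdot)}$, this proves \eqref{upstream}.

{\it Step 2.} We show that, for $\eta$ small,
\begin{equation}\label{three}
G_\chi\geq ca,\qquad\vartheta\Lambda\leq Ca,\qquad G_\chi-\vartheta G_\psi\geq ga,
\end{equation}
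with $c,C$ independent of $\eta$. The first bound follows from \eqref{K1} and $\av\chi=\vartheta a$. Next, apply \eqref{upstream} to $\bar\xi$ and to $\xi$, subtract the equality at $1$, and integrate. By \eqref{K3} we get $\av{\cK_g\chi-\vartheta\cK_{2g}\psi}\geq cg\iota\Lambda$. By \eqref{K2} and $\vartheta\leq\eta\iota$,
\begin{equation}\label{slack}
G_\chi-\vartheta G_\psi\geq cg\iota\Lambda-Cga .
\end{equation}
So $\vartheta G_\psi\leq Ca$, and \eqref{K1} gives the second bound. The third one is clear if $\vartheta G_\psi\leq G_\chi/2$. Otherwise \eqref{K1} gives $\vartheta(a+\Lambda)\geq ca$, so that $\iota\Lambda\geq ca/\eta$, and we use \eqref{slack}.

{\it Step 3.} Let $\varpi=a/(2\bar\jmath\sqrt q)=\sqrt q/(2(\eta-\sqrt q))$. Both $\sqrt q$ and $a/\bar\jmath$ are at most $2\eta\varpi$, and
\[
\frac{\partial_t\cN}{\bar\jmath}=(1+\varpi)\partial_tq-\frac qa\partial_ta+\frac q{\bar\jmath}\partial_tj-\frac q{gt^2\bar\jmath}.
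\]
Lemma \ref{evol} and \eqref{three} give
\[
\frac qa\partial_ta\leq\vartheta G_\psi+C\sqrt q\,a,\qquad\frac q{\bar\jmath}|\partial_tj|\leq C\frac{a^2}{\bar\jmath},\qquad\frac q{gt^2\bar\jmath}\leq\frac{\eta a}{gt^2\bar\jmath^{\,2}}\leq\eta ga .
\]
Therefore $\partial_t\cN/\bar\jmath\geq(1-\eta)ga+\varpi(c-C\eta)a$. This is positive for $\eta$ small, a contradiction.
\end{proof}

Let $\Sigma=\av{\zeta^{g-\nu}}$. Then $j\leq\Sigma\leq j+a\leq2\Sigma$. As $r$ goes from $0$ to $\infty$, $\Sigma$ decreases from $\infty$ to $0$, while $r^g\Sigma$ is nondecreasing and at most $1$. We set $\beta=\eta^3/1024$.

\begin{cor}\label{tails}
Fix $t,x$, and suppose that $\Sigma(\rho)\geq1/(3gt)$. There is $\ell\in(0,\rho]$ such that
\begin{gather*}
a(\rho)\leq2(\ell/\rho)^\beta\Sigma(\rho),\qquad J_t(x)\leq C(\rho/\ell)^g\Sigma(\rho),\\
\int\Big(\frac d\ell+\frac\ell d\Big)^{\beta/2}\zeta(d/\rho)\,f_t(dy)\leq C\rho^g\Sigma(\rho).
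\end{gather*}
\end{cor}

\begin{proof}
For $r\leq\rho$ we have $1/(gt)\leq3(j+a)$. By Proposition \ref{liyau}, either $\sqrt q\geq\eta/8$ or $qj/a\geq\eta/8$. Now $r\partial_r\log j=q-g$ and $-r\partial_ra=\av{g\psi+u\psi'}\geq\av{\psi\zeta^2}$. Since $\chi\leq\psi\zeta^{2/3}$, Jensen's inequality gives $\av{\psi\zeta^2}\geq a(qj/a)^3$. Hence $r\partial_r\log(j/a)\geq\beta$ on $(0,\rho]$.

We have $j\leq a$ for $r\leq\e/2$. Let $\ell$ be the largest $r\leq\rho$ with $j\leq a$. The first bound follows. For $r\leq\rho$ we also get
\[
f_t(r/2\leq d\leq r)\leq Cr^g\min(j,a)\leq C\rho^g\Sigma(\rho)\min(r/\ell,\ell/r)^\beta .
\]
The other two bounds follow by summing over dyadic $r\leq\rho$, and by using the first bound on $\{d\geq\rho\}$.
\end{proof}

We can now describe the points of high collision frequency.

\begin{prop}\label{iso}
There is $\delta=\delta(m)\in(0,1/10]$ with the following property. Suppose that $D:=gtJ_t(\bar x)\geq g^{-1/2}$. Then there are $x_0\in\rd$, $\rho>\e$, $M\in(0,1]$ and $p>0$ such that
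\begin{equation}\label{param}
M\rho^{-g}=\frac1{gt},\qquad c\frac{\e^2}{\rho^2}\leq p\leq D^{-\beta/(2g)},\qquad|\bar x-x_0|\leq C\rho D^{-\beta/(4g)},
\end{equation}
and such that the following holds for $t\leq s\leq t_1:=tp^{-\delta g}$. First,
\begin{equation}\label{S1}
f_s(B(x_0,\rho))\geq M/2,\qquad\int\psi(d(x_0,y)/\rho)f_s(dy)\leq p^{1/2}M .
\end{equation}
Second, for each $x\in B(x_0,\rho)$ there is $\ell=\ell(s,x)\in[c\rho p^{2/\beta},\rho]$ with
\begin{equation}\label{S2}
\int\Big(\frac d\ell+\frac\ell d\Big)^{\beta/2}\zeta(d/\rho)\,f_s(dy)\leq CM,\qquad d=d(x,y).
\end{equation}
\end{prop}

Note that $p\leq g^{\beta/(4g)}$. Any fixed positive power of $p$ is thus smaller than any fixed power of $g$, once $g$ is small.

\begin{proof}
{\it Step 1.} Define $\rho$ by $\Sigma(t,\bar x,\rho)=1/(gt)$, and put $M=\rho^g/(gt)\leq1$. Corollary \ref{tails} gives $(\rho/\ell)^g\geq cD$, hence $gt\,a(t,\bar x,\rho)\leq2(cD)^{-\beta/g}$.

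Take $k$ as in Lemma \ref{rough}, with $\lambda=\beta/16$. Then $\psi\leq k\leq CU^{2\lambda}\psi$ and $U^{2\lambda}\leq D^{\beta/(4g)}$. For $s\geq t$, let $\rho_s=\rho(s/t)^{1/g}$, so that $M\rho_s^{-g}=1/(gs)$. Set
\[
p_s(x)=\frac1M\int k\Big(\frac{d(x,y)}{\rho_s}\Big)f_s(dy),\qquad\mu_s(x)=\frac1M\int\zeta\Big(\frac{d(x,y)}{\rho_s}\Big)f_s(dy).
\]
We obtain $\bar p:=p_t(\bar x)\leq D^{-\beta/(2g)}$, and $\mu_t(\bar x)=1+o(1)$ as $g\to0$. By Markov's inequality, $f_t$ gives mass at least $M/2$ to $\{d(\bar x,\cdot)\leq C\rho\bar p^{1/2}\}$. In particular $\e<\rho$. Let $x_0$ minimize $p_t$ on the closed ball $B(\bar x,4\rho)$, and let $p=p_t(x_0)\leq\bar p$. The mass just found forces $|x_0-\bar x|\leq C\rho\bar p^{1/2}$ and $p\geq c\e^2/\rho^2$. This proves \eqref{param}. Moreover $\mu_t(x_0)=1+o(1)$.

{\it Step 2.} Suppose that $p_s(x)\leq g$ and $\mu_s(x)\leq10$. With $u=d(x,y)/\rho_s$, and since $U^{-g}=g$,
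\[
\int\big[(1+u)^{-g}+g^{-1}(U+u)^{-g}\big]f_s(dy)\leq CM\big(\mu_s+p_s/g\big)\leq CM .
\]
We apply Lemma \ref{rough}(i) to $p_s$, and Lemma \ref{evol}, with $\Lambda\leq Ca/g$, to $\mu_s$. The variation of $\rho_s$ is controlled by $|uk'|\leq2k$ and $|u\zeta'|=\chi\leq k$. This gives
\begin{equation}\label{life}
|\partial_sp_s(x)|\leq\frac{C_0}{gs}p_s(x),\qquad|\partial_s\mu_s(x)|\leq\frac C{g^2s}p_s(x).
\end{equation}
Let $\delta=\min(1/10,1/(8C_0))$. A continuity argument shows that, on $[t,t_1]$, we have $p_s(x_0)\leq p^{7/8}$ and $\mu_s(x_0)=1+o(1)$. For $x\in B(x_0,\rho)$ it follows that $\mu_s(x)\leq10$. As $p_t(x)\geq p$, \eqref{life} also yields $p_s(x)\geq p^{9/8}$ on $[t,t_1]$.

{\it Step 3.} We return to the radius $\rho$. Let $z=\rho_s/\rho\in[1,p^{-\delta}]$. We have
\[
z^{-g}\psi(u/z)\leq\psi(u)\leq z^2\psi(u/z),\qquad0\leq\zeta(u/z)-\zeta(u)\leq Cz^g\psi(u).
\]
This gives the second part of \eqref{S1}, then $\rho^gj(s,x_0,\rho)=M(1+o(1))$, and then the first part of \eqref{S1}. For $x\in B(x_0,\rho)$ it gives
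\[
\tfrac13\leq gt\,\Sigma(s,x,\rho)\leq C,\qquad gt\,a(s,x,\rho)\geq cU^{-2\lambda}p^{9/8+\delta g}\geq p^2,
\]
where we used $U^{2\lambda}\leq p^{-1/2}$. Corollary \ref{tails}, applied at $(s,x)$, provides \eqref{S2} and the lower bound on $\ell$.
\end{proof}

\section{Estimating the dual equation}\label{dual}

We fix $K_0=(1-\varkappa)/2$ and $K=K_0/g$. Let $f,\tf$ be global $\e$-solutions, $\e>0$. We say that $\tf$ is \emph{close} to $f$ on $[0,\tau]$ if $\int F\,d\bar f_s\leq2\int F\,df_s$ for all $s\leq\tau$ and all positive $F$ such that
\begin{equation}\label{class}
F(y)\leq F(z)(1+|y-z|/\e)^2\quad\text{for all }y,z .
\end{equation}
The function $\alpha(x,\cdot)$ and the integrands in \eqref{S1} and \eqref{S2} satisfy \eqref{class}. Since also $\bar f\geq f/2$, the bounds of Proposition \ref{iso} then hold for $\bar f$, up to a factor $2$.

\begin{prop}\label{inner}
Let $\tf$ be close to $f$ on $[0,\tau]$, and let $H$ solve \eqref{Heq} with $n\geq n_0(m,\varkappa)$. Let $t\leq\tau$, $\bar x$ and $t_1$ be as in Proposition \ref{iso}, and let $t_2=\min(t_1,\tau)$. If $\|H_s\|\leq1$ on $[t,t_2]$ and $\|H_{t_2}\|\leq(t/t_1)^K$, then
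\[
\int\alpha\,\omega_t(\bar x,y)\,\bar f_t(dy)\leq\frac C{gt}.
\]
\end{prop}

\begin{proof}
We shall choose two large constants $C_1,N$ and a small constant $\kappa\leq\beta\delta K_0/8$, all independent of $g$. In this proof, $c$ and $C$ do not depend on them, while $C_*$ may.

{\it Step 1. The barriers.} Let $\mathcal B=B(x_0,\rho)$ and $v(y)=|y-x_0|/\rho$. We call $y$ \emph{near} if $v(y)\leq3$ and \emph{far} otherwise. Let $\Theta=\min(1,(6-v)^+)$, and set
\begin{gather*}
X=p^{\delta K_0/2},\qquad\Phi_s=X^2(3-s/t_1),\qquad W(r)=\min(r/\rho,10)^\kappa,\\
h=\min(v,1)^N,\qquad b_s(x)=\frac1M\int W(d(x,y))\Theta(y)f_s(dy).
\end{gather*}
We will prove that, for $s\in[t,t_2]$ and all $x,\tx$,
\begin{align}
|A_s(x)|&\leq C_1Xb_s(x)+2h(x),\label{bar1}\\
|H_s(x)-H_s(\tx)|&\leq XW(|x-\tx|)+\Phi_s+2h(x)+2h(\tx).\label{bar2}
\end{align}
These are trivial when one of the points lies outside $\mathcal B$.

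Let $x\in\mathcal B$, $\ell=\ell(s,x)$ and $\cJ=M\ell^{-g}\geq1/(gt)$. By \eqref{S1}, \eqref{S2} and Markov's inequality, the set $\{y\in\mathcal B:d\asymp\ell\}$ has $f_s$-mass at least $M/4$. Hence $b_s(x)\asymp(\ell/\rho)^\kappa$, and for $\Delta\geq0$,
\begin{equation}\label{rates}
\int\frac{\bar f_s(dy)}{(d+\Delta)^g}\geq\frac{cM}{\max(\ell,\Delta)^g},\qquad\int_{\rm near}\alpha\Big(\frac d\ell+\frac\ell d\Big)^{\beta/3}\bar f_s(dy)\leq C\cJ .
\end{equation}
The bound on $\kappa$ gives $b_s\geq cX^{1/2}$ on $\mathcal B$, so $\Phi_s\leq Xb_s$ there. As $\|H_{t_2}\|\leq X^2$, both barriers hold at time $t_2$.

{\it Step 2. Negligible terms.} Let $w(y)=v(y)$ for near $y$, and $w(y)=v(y)^\nu/\nu$ for far $y$. For $x\in\mathcal B$, \eqref{S1}, \eqref{S2} and the Cauchy--Schwarz inequality give
\[
\int\alpha w\,\bar f_s(dy)\leq C\cJ p^{1/4}+\frac{Cp^{1/2}}{g^2t}\leq\frac{p^{1/5}}t .
\]
We call \emph{negligible} any term bounded by $C_*p^{1/5}/t$. Such terms are much smaller than $-\partial_s\Phi_s$ and than $\cJ Xb_s(x)$, which both exceed $p^{1/10}/t$.

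On $\cD(x,y)$ we have $v^2\leq v(x)^2+v(y)^2$, hence $h\leq2h(x)+C_*w(y)$. For far $y$, Lemma \ref{rot} gives
\begin{equation}\label{far}
\int\min(1,|Q|d/\rho)^\kappa\,d\Pi\leq Cw(y).
\end{equation}
For near $y$, the identity $x'-x_0=P(x-x_0)+Q(y-x_0)$ gives $h(x')\leq|Pe|^Nh(x)+C_*|Q|w(y)$, where $e$ is the direction of $x-x_0$. In both cases,
\begin{equation}\label{hdamp}
\int[h(x')-h(x)]\,d\Pi_n\leq-\Gamma h(x)+C_*w(y),\qquad\Gamma=\int(1-|Pe|^N)\,d\Pi_n .
\end{equation}
By Lemma \ref{rot} and $|Pe|^2=1-|Qe|^2$, we can make $\Gamma$ as large as we wish by taking $N$ and then $n_0$ large. It will absorb all the terms $Ch(x)$ below.

When \eqref{bar1} and \eqref{bar2} hold, we have for $x\in\mathcal B$ and near $y$
\begin{align}
\sup_{\cD(x,y)}|H-H(x)|&\leq CX\Big(\frac{d+\ell}\rho\Big)^\kappa+Ch(x)+C_*w(y),\label{osc1}\\
\omega(x,y)&\leq C_*X\Big(\frac{d+\ell}\rho\Big)^\kappa+Ch(x)+C_*w(y).\label{osc2}
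\end{align}
For $\tx\in\mathcal B$, the quantity $\tilde\omega$ of Lemma \ref{hess}(ii) obeys \eqref{osc2} with the extra term $Ch(\tx)$. For far $y$, these three quantities are at most $2\leq w(y)$.

{\it Step 3. The function $b$ varies slowly.} Since $(1+z)^\kappa-1\leq C\kappa z^{\beta/4}$ and $\int|Q|^{\beta/4}d\Pi\leq C$, we have
\begin{equation}\label{slow}
\int[W(r+|Q|r')-W(r)]\,d\Pi\leq C\kappa W(r)(r'/r)^{\beta/4}.
\end{equation}
Let $x\in\mathcal B$. For near $y$, \eqref{slow} and \eqref{S2} give $\int[b_s(x')-b_s(x)]d\Pi_n\leq C\kappa b_s(x)(d/\ell)^{\beta/4}$. For far $y$, this integral is at most $Cw(y)$ by \eqref{far}.

To bound $\partial_sb_s(x)$, we apply \eqref{weak} to $F=W(d(x,\cdot))\Theta$. If $y_1,y_2$ are both near, then $\Theta=1$ before and after their collision. With $d_i=d(x,y_i)$, \eqref{slow} gives
\[
\alpha(y_1,y_2)\cA F(y_1,y_2)\leq C\kappa(d_1+d_2)^{\beta/4-g}\sum_iW(d_i)d_i^{-\beta/4}.
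\]
The other pairs give a negligible term, by Lemma \ref{rough}(ii) centred at $x_0$, \eqref{S1} and \eqref{S2}. Using \eqref{S2} again, we find that, up to negligible terms,
\begin{equation}\label{bslow}
\partial_sb_s(x)+\iint\alpha[b_s(x')-b_s(x)]\,d\Pi_n\,\bar f_s(dy)\leq C\kappa\cJ b_s(x).
\end{equation}

{\it Step 4. Contact in \eqref{bar1}.} Let $U=\pm A_s(x)e\cdot e-C_1Xb_s(x)-2h(x)$ vanish, with $x\in\mathcal B$ and $|e|=1$. Then
\[
\pm[A(x')-A(x)]e\cdot e\leq C_1X[b(x')-b(x)]+2[h(x')-h(x)].
\]
Take the traceless part of \eqref{Heq}. Using Lemma \ref{hess}(i) and (iii), \eqref{rates}, \eqref{hdamp}, \eqref{osc1}, \eqref{osc2} and \eqref{bslow}, we get, up to negligible terms,
\[
-\partial_sU\leq\cJ Xb_s(x)\big(-cC_1+C+C\kappa C_1+C_*g\big).
\]
The bracket is at most $-1$ if $\kappa$ is small, $C_1$ is large, and then $g$ is small.

{\it Step 5. Contact in \eqref{bar2}.} Let $V(x,\tx)$ be the right side of \eqref{bar2}, and let $U=[H_s(x)-H_s(\tx)]e\cdot e-V(x,\tx)$ vanish. Then $x,\tx\in\mathcal B$ and $\Delta=|x-\tx|>0$. For each $y$, let $\tilde\alpha=\alpha(\tx,y)$ and $\alpha_0=\min(\alpha,\tilde\alpha)$. We split
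\begin{multline*}
\alpha\cM H(x,y)-\tilde\alpha\cM H(\tx,y)=\alpha_0[\cM H(x,y)-\cM H(\tx,y)]\\
+(\alpha-\alpha_0)\cM H(x,y)-(\tilde\alpha-\alpha_0)\cM H(\tx,y).
\end{multline*}
Let $\tx',\tilde y'$ result from the collision of $\tx$ and $y$ with the same $R$. Tested against $e$, the first bracket is at most
\[
\int\big[|Pe|^2V(x',\tx')+|Qe|^2V(y',\tilde y')-V(x,\tx)\big]d\Pi_n .
\]
The term $\Phi_s$ cancels. Since $|x'-\tx'|\leq\Delta$ and $|y'-\tilde y'|\leq|Q|\Delta$, the term $XW$ contributes at most
\[
-XW(\Delta)\int|Qe|^2(1-|Q|^\kappa)\,d\Pi_n\leq-c\kappa XW(\Delta).
\]
The terms $h$ contribute at most $(C-2\Gamma)(h(x)+h(\tx))+C_*w(y)$.

For the second term, we use $[H(x')-H(x)]e\cdot e\leq V(x',\tx)-V(x,\tx)$, Lemma \ref{hess}(iii) and the subadditivity of $W$. This gives
\[
\cM H(x,y)e\cdot e\leq X\int W(|Q|d)\,d\Pi-2\Gamma h(x)+C\omega(x,y)+C_*w(y).
\]
The integral is at most $C_*(d/\rho)^\kappa$, and at most $Cw(y)$ if $y$ is far. The prefactor is small: $\alpha-\alpha_0\leq\alpha\min(1,g\log(1+\Delta/d))$. The third term is symmetric.

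Finally, we bound $E(x,y)-E(\tx,y)$ by Lemma \ref{hess}(ii) if $\Delta\leq d/2$. Otherwise $\Delta\geq d(\tx,y)/3$ as well, and we apply Lemma \ref{hess}(i) to each term.

We now collect these bounds, using \eqref{osc2}. The total coefficient of $h(x)$ is at most $(C-2\Gamma)\alpha\leq0$, and similarly for $h(\tx)$. The terms $w$, which include the contribution of all far $y$, are negligible after integration. What remains is the damping $-c\kappa XW(\Delta)\alpha_0$ and, for near $y$, the error
\[
C_*gX\alpha\Big(\frac\Delta d\Big)^{\kappa'}\Big(\frac{d+\ell}\rho\Big)^\kappa,
\]
together with its analogue at $\tx$. Here we may take any $\kappa'\in[\kappa/2,\kappa]$. We choose $\kappa'=\kappa$ if $\Delta\leq\ell$, and $\kappa'=\kappa-g$ otherwise. By \eqref{rates}, the error integrates to at most
\[
C_*gXW(\Delta)\frac M{\max(\ell,\Delta)^g}\leq C_*gXW(\Delta)\int\alpha_0\,\bar f_s(dy).
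\]
For small $g$, the damping absorbs it. The negligible terms are absorbed by $\partial_s\Phi_s$. Hence $-\partial_sU\leq0$.

{\it Step 6.} The maximum principle, applied to the two barriers together, proves \eqref{bar1} and \eqref{bar2}. By \eqref{osc2}, $\omega_t(\bar x,y)\leq C_*(X+h(\bar x)+w(y))$. By \eqref{param}, $X$ and $h(\bar x)$ are at most $1/D$. As $\int\alpha(\bar x,y)\bar f_t(dy)\leq2D/(gt)$, the proof is complete.
\end{proof}

\begin{prop}\label{lip}
For $\e\in(0,1]$, $\tau\leq T$, and $f_0,\tf_0\in\cP_2$ with the same momentum,
\[
Z(S_\tau f_0,S_\tau\tf_0)\leq C_T\,\e^{\varkappa-1}Z(f_0,\tf_0).
\]
\end{prop}

\begin{proof}
By Lemma \ref{crude} we may assume that $\tau\geq\e^g$.

{\it Step 1.} Suppose that $\tf$ is close to $f$ on $[0,\tau]$. Let $H$ solve \eqref{Heq} with $\|H_\tau\|\leq1$ and $n\geq n_0$. Put
\[
T_*=2\tau^2\e^{-g},\qquad Y(t)=(T_*/t)^K,\qquad z=\max\Big(1,\sup_{[\e^g,\tau]}\|H_t\|/Y(t)\Big)<\infty .
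\]
We claim that for all $t\in[\e^g,\tau]$ and all $x$,
\begin{equation}\label{key}
\int\alpha\,\omega_t(x,y)\,\bar f_t(dy)\leq Cg^{-3/2}\,\frac{zY(t)}t .
\end{equation}
If $gtJ_t(x)<g^{-1/2}$, this follows from $\omega_t\leq\|H_t\|$. Otherwise Proposition \ref{iso} applies. By \eqref{param} and $\rho^g\leq t$, we have $t_1\leq t(C\rho^2/\e^2)^{\delta g}\leq T_*$. Consequently $\|H_{t_2}\|\leq zY(t_1)=zY(t)(t/t_1)^K$: this is clear if $t_1\leq\tau$, and if not it follows from $\|H_\tau\|\leq1\leq Y(t_1)$. Proposition \ref{inner}, applied to $H/(zY(t))$, gives \eqref{key}.

Inserting \eqref{key} in \eqref{maxH}, we obtain
\[
\|H_t\|\leq1+Cg^{-1/2}K^{-1}zY(t)\leq(1+z/2)Y(t)
\]
for small $g$. Hence $z\leq2$. Lemma \ref{crude}(ii) on $[0,\e^g]$ then gives $\|H_0\|\leq CY(\e^g)=C(2\tau^2)^K\e^{\varkappa-1}$. We conclude by \eqref{duality}.

{\it Step 2.} Fix $f_0$. We check that $\tf$ is close to $f$ on $[0,\tau]$ when $Z(f_0,\tf_0)$ is small enough. The functions in \eqref{class}, normalized by $F(0)=1$, are locally equicontinuous and lie between $(1+|y|/\e)^{-2}$ and $(1+|y|/\e)^2$. Their integrals are thus bounded below, and converge uniformly, along any sequence converging for $W_2$. Now if $Z(f_0,\tf^i_0)\to0$ and $s_i\to s$, then $\tf^i_{s_i}$ and $f_{s_i}$ both tend to $f_s$ for $W_2$, by Lemma \ref{crude}. This proves the assertion.

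So the inequality holds for each $f_0$ and all $\tf_0$ in a neighbourhood of $f_0$. Since $Z$ is induced by a norm, the general case follows by moving along the segment from $f_0$ to $\tf_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be a weak solution, $\tau\leq T$, $\e\in(0,1]$, and $s_i=i\tau/l$ for $0\leq i\leq l$. By Proposition \ref{lip} and \eqref{consist},
\begin{align*}
Z(f_\tau,S_\tau f_0)&\leq\sum_{i=1}^lZ\big(S_{\tau-s_i}f_{s_i},S_{\tau-s_i}S_{\tau/l}f_{s_{i-1}}\big)\\
&\leq C_T\,\e^{\varkappa-1}\e^{2-g}e^{C\tau\e^{-g}/l}.
\end{align*}
Letting $l\to\infty$, we get
\begin{equation}\label{rate}
Z(f_\tau,S_\tau f_0)\leq C_T\,\e^{1+\varkappa-g}.
\end{equation}
The same holds for $\tf$. By Proposition \ref{lip} again,
\[
Z(f_\tau,\tf_\tau)\leq C_T\big(\e^{\varkappa-1}Z(f_0,\tf_0)+\e^{\varkappa}\big).
\]
We take $\e=\min(1,Z(f_0,\tf_0))$, or let $\e\to0$ if $f_0=\tf_0$.
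\end{proof}

\section{Application to well-posedness}\label{appl}

\begin{proof}[Proof of Corollary \ref{wp}]
Existence is Lemma \ref{crude}(i), uniqueness follows from Theorem \ref{main}, and the rate is \eqref{rate}. Suppose that $f^i_0\to f_0$ for $W_2$. The equation commutes with translations, so we may assume that all these measures have the same momentum. Then $Z(f^i_0,f_0)\to0$. By Theorem \ref{main}, $Z(f^i_t,f_t)\to0$, and so $f^i_t\to f_t$ for $W_2$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{rot}]
Let $\pi_0(dS)=\frac2\pi(1-S^2)^{-1/2}dS$ on $(0,1)$, and
\[
\pi_1(dS)=\pi_0(dS)+(1+\nu)\Big(\int_S^1z^\nu\pi_0(dz)\Big)S^{-1-\nu}dS .
\]
Under $\Pi$, the axis of $R$ is uniform, and $S=|Q|$, the sine of half its angle, is distributed according to $\pi_1$. The stated bounds are clear. For a unit vector $e$, the distribution of $Re$ is invariant under rotations around $e$. Moreover $\xi=|Qe|=S(1-O^2)^{1/2}$, with $O$ uniform on $[0,1]$. For $z>\nu$, and $\Gamma$ Euler's function,
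\[
\int S^z\pi_1(dS)=\frac{\Gamma(\frac{z+1}2)}{\sqrt\pi\,\Gamma(\frac z2+1)}\,\frac{z+1}{z-\nu},\qquad\int_0^1(1-O^2)^{z/2}dO=\frac{\sqrt\pi\,\Gamma(\frac z2+1)}{2\Gamma(\frac{z+3}2)} .
\]
The product is $1/(z-\nu)$. So $\xi$ is distributed according to $\xi^{-1-\nu}d\xi$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hess}]
Subtracting a multiple of $|x|^2$ from $\phi$, we may assume that $|H|\leq\omega$ on $\cD(x,y)$. The integrand of
\[
\nabla_x\cA_n\phi=\int\big[\nabla\phi(x')-\nabla\phi(x)+Q^T(\nabla\phi(y')-\nabla\phi(x'))\big]d\Pi_n
\]
is $O(|Q|d\,\omega)$. So $|\nabla_x\cA_n\phi|\leq Cd\,\omega$, and similarly $|\cA_n\phi|\leq Cd^2\omega$. As $|D^i\alpha|\leq Cg\alpha d^{-i}$ for $i=1,2,3$, (i) follows.

For (ii), normalize so that $|H|\leq\tilde\omega$, and let $\Delta=|x-\tx|$. Between $x$ and $\tx$, the integrand above changes by at most $C\tilde\omega\min(\Delta,|Q|d)\leq C\tilde\omega(\Delta d|Q|)^{1/2}$. This is integrable for $\Pi$. The variations of the other factors in $E$ contribute $O(g\alpha\tilde\omega\Delta/d)$.

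For (iii), write $H=H(x)+(H-H(x))$. Since $P=I-Q$, the second part gives the integral and the remainder. The first part gives $\frac12\int[R^TH(x)R-H(x)]d\Pi_n$. By Schur's lemma this equals $-c_nA(x)$. Here $c_n=\frac14\int|R^TA_0R-A_0|_{HS}^2\,d\Pi_n\asymp1$, for any traceless symmetric $A_0$ of unit Hilbert--Schmidt norm.
\end{proof}

\begin{proof}[Proof of Lemma \ref{oned}]
Let $F\in\{\chi,\psi\}$ and $0\leq p\leq2g$. For $u\leq4$, we have $\cK_0F=O(u^4)$, because $\cK_0$ annihilates $u^2$. We also have $\cK_pF-\cK_0F=O(gu^2)$. Since $\chi\asymp\psi\asymp u^2$ and $L=0$ there, all the claims follow.

Let $u>4$. Write $\cK_pF=Y_pF+V_pF$, where
\[
V_pF=\int_0^1\xi^pF(\xi u)\frac{d\xi}{\xi^{1+\nu}}=u^{\nu-p}\int_0^uF(z)z^{p-1-\nu}dz .
\]
From $|uF'|\leq2F$ and $F(\bar\xi u)\leq F(u)/\bar\xi$, we get $Y_0F=O(F)$ and $Y_pF-Y_0F=O(gF)$. Hence $u^{-g}Y_0F-Y_pF=O((g+1-u^{-g})F)$.

For $F=\chi$, this is $O(g\psi)$. Moreover $u^{-g}V_0\chi\asymp\psi$, and
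\[
u^{-g}V_0\chi-V_g\chi=u^{\nu-g}\int_0^u\chi(z)(1-z^g)z^{-1-\nu}dz=O(g\psi).
\]

For $F=\psi$, put $\Psi=z^{g-\nu}\psi(z)$. Then $\Psi\leq z^2$, and $\Psi=1+O(z^{-2})$. So the numbers $e_\pm=\int_0^u(\Psi-\mathbf 1_{z\geq1})z^{-1\pm g}dz$ are $O(1)$ and differ by $O(g)$. We compute
\[
u^{-g}V_0\psi=u^{\nu-g}\Big[\frac{1-u^{-g}}g+e_-\Big],\qquad V_{2g}\psi=u^{\nu-g}\Big[\frac{1-u^{-g}}g+u^{-g}e_+\Big].
\]
Since $L/m\leq u^{\nu-g}(1-u^{-g})/g\leq L$, we obtain \eqref{K1} and \eqref{K2}. For \eqref{K3}, restrict the integral to $1/u\leq\xi\leq2/u$, where $1-\xi^\nu\geq(1-u^{-\nu})/2$.
\end{proof}

The last two proofs use the following facts on a single collision. By translation and scaling, take $x=0$ and $r=1$. Let $z=|y_1-y_2|$, and let $u_1',u_2'$ be the values of $u$ after the collision. Each particle makes a jump of length $\xi z$, at rate $\alpha\,\xi^{-1-\nu}d\xi$, where now $\alpha=\alpha(y_1,y_2)\leq z^{-g}$. As $u_i$ is the norm of $(y_i,\e)$ in $\mathbb R^4$,
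\begin{equation}\label{kin}
\begin{gathered}
|z-u_2|\leq u_1,\qquad|u_i-\xi z|\leq u_i'\leq u_i+\xi z,\qquad|u_2'-\bar\xi z|\leq u_1,\\
u_1'^2-u_1^2=u_2^2-u_2'^2=\xi^2u_2^2+O(\xi u_1u_2).
\end{gathered}
\end{equation}
If $u_1\leq u_2/4$, then $\alpha=u_2^{-g}(1+O(u_1/u_2))$. Call the jump of particle $i$ \emph{short} if $\xi z\leq u_i/2$, and \emph{long} otherwise. Long jumps occur only if $z\asymp u_2$. Put $R_i=u_2^{-g}(u_2/u_i)^\nu$. Treating the cases $u_1\leq u_2/4$ and $u_1>u_2/4$ separately, we find:
\begin{itemize}
\item[(a)] the integral of $\xi z/u_i$ over the short jumps is at most $CR_i$;
\item[(b)] for $\varrho\leq3u_i$, the long jumps with $u_i'\leq\varrho$ have total rate at most $CR_i\varrho/u_i$, since they satisfy $|\xi z-u_i|\leq\varrho$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{evol}]
Write $F_i=F(u_i)$ and $\varsigma=u\zeta^2$. Let $\sum$ run over $(i,l)\in\{(1,2),(2,1)\}$. We show that, for any number $q\in[0,1]$,
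\begin{align}
\cC(\chi-q\zeta)&\geq\sum\big[\zeta_iu_l^{-g}\cK_0\chi(u_l)-(\chi_i-q\zeta_i)L_l-C(\varsigma_i+q\zeta_i)\psi_l\big],\label{P1}\\
\cC\psi&\leq\sum\big[\zeta_iu_l^{-g}\cK_0\psi(u_l)+C\varsigma_i(\psi_l+L_l)\big]+C\psi_1\psi_2,\label{P2}\\
|\cC\zeta|&\leq C\sum\zeta_i(\psi_l+L_l)+C\psi_1\psi_2 .\label{P3}
\end{align}
The lemma follows by integrating against $\frac12f_t\otimes f_t$. Indeed, take for $q$ its value at time $t$. Then $j\partial_tq$ is the derivative of $\av{\chi-q\zeta}$ with $q$ frozen. The term in $L$ in \eqref{P1} integrates to zero. Finally $\av\varsigma\leq j\sqrt q$, because $\varsigma^2=\chi\zeta$.

{\it Case 1: $u_1\leq1$ or $u_2\leq4$.} We claim that for $F\in\{\chi,\psi,1-\zeta\}$,
\begin{equation}\label{star}
\cC F=u_2^{-g}\cK_0F(u_2)-F_1L_2+O(u_1\psi_2).
\end{equation}
Each such $F$ is a smooth function of $u^2$, with $F(0)=0$, $0\leq F\leq1$ and $|F'|\leq C/(1+u)$.

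Suppose first that $u_2\leq4$. Subtracting a multiple of $u^2$, we may assume that $F=O(u^4)$. If $u_1>u_2/4$, both $\cC F$ and $u_2^{-g}\cK_0F(u_2)$ are $O(u_2^{4-g})=O(u_1u_2^2)$. If $u_1\leq u_2/4$, the last line of \eqref{kin} shows that the integrands of $\cA F$ and $\cK_0F(u_2)$ differ by $O(\xi u_1u_2^3)$. This gives \eqref{star}.

Suppose next that $u_1\leq1$ and $u_2>4$. By \eqref{kin}, $u_2'=\bar\xi u_2+O(\xi u_1)$, so $F(u_2')=F(\bar\xi u_2)+O(\xi u_1)$. For $\xi\leq1/u_2$, the last line of \eqref{kin} gives $F(u_1')-F_1=F(\xi u_2)+O(\xi u_1u_2)$. For $\xi>1/u_2$, we have $u_1'=\xi u_2+O(u_1)$, so $F(u_1')=F(\xi u_2)+O(u_1/(\xi u_2))$. Integration yields
\[
\cA F=\cK_0F(u_2)-F_1u_2^gL_2+O(u_1u_2^\nu).
\]
This is $O(u_2^\nu\log u_2)$, so replacing $\alpha$ by $u_2^{-g}$ costs $O(u_1\psi_2)$. Thus \eqref{star} holds.

In Case 1 we have $\zeta_1\asymp1$, $\varsigma_1\asymp u_1$, $1-\zeta_1=O(u_1)$, $L_1=0$, and $\zeta_2u_1^{-g}\cK_0F(u_1)=O(u_1\psi_2)$. Also $u^{-g}\cK_0(1-\zeta)=L+O(\psi)$. So \eqref{star} implies \eqref{P1}, \eqref{P2} and \eqref{P3}.

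{\it Case 2: $u_1>1$ and $u_2>4$.} Now $\varsigma_i\asymp\zeta_i\asymp1/u_i$, $R_1\leq C\psi_2$ and $R_2\leq C\psi_1$. By \eqref{K1}, the terms containing $\cK_0$ are of the size of the error terms, and we may ignore them. By (a), the short jumps of particle $i$ contribute $O(\zeta_iR_i)$ to $\cC\chi$ and $\cC\zeta$, and $O(\psi_iR_i)$ to $\cC\psi$. These are admissible errors. The total rate $\lambda_i$ of the long jumps satisfies $\lambda_2\leq CR_2$ and
\[
L_2-C\psi_2\log(2u_1)\leq\lambda_1\leq L_2+C\psi_2 .
\]

For \eqref{P1}, let $F=\chi-q\zeta$. Then $-q\zeta^3\leq F\leq\zeta$. By (b) and a dyadic summation, the integral of $\zeta^3(u_i')$ over the long jumps is $O(\zeta_iR_i)$. It remains to compare the loss terms $-F_i\lambda_i$ with $-F_iL_l$. If $F_i\geq0$, the upper bounds on $\lambda_i$ suffice. If $F_i<0$, then $|F_i|\leq\zeta_i^3$, and we use the lower bound on $\lambda_1$ and the inequality $L_1\leq C\psi_1\log(2u_2)$.

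For \eqref{P2} and \eqref{P3}, (b) shows that the integral of $\psi(u_i')+\zeta(u_i')$ over the long jumps with $u_i'\leq u_i$ is $O(\psi_iR_i)=O(\psi_1\psi_2)$. When $u_i'>u_i$, we have $\psi(u_i')-\psi_i\leq Cu_i^{-2}$ and $\zeta(u_i')\leq\zeta_i$. The upper bounds on $\lambda_i$ then conclude the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rough}]
(i) If $u_2\leq1/2$, then $k=u^2$ before and after the collision, and $\cC k=0$. Let $u_2>1/2$. By (a) and (b), the jumps of length at most $2u_i$ contribute $O(k(u_i)R_i)$. After a jump of length $\varrho>2u_i$, we have $u_i'\asymp\varrho$. Hence
\[
|\cC k|\leq Cu_2^{\nu-g}\int_{u_1}^{2u_2}\big(k(\varrho)+k(u_1)\big)\varrho^{-1-\nu}d\varrho .
\]
On $(0,U]$, the function $k(\varrho)\varrho^{-\nu-\lambda/2}$ is increasing. If $u_2\leq U$, the right side is thus at most $C\lambda^{-1}k(u_2)u_2^{-g}$. If $u_2>U$, let $V=\max(U,u_1)$. As $k$ is nonincreasing on $[U,\infty)$, the right side is at most
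\[
C\nu^{-1}u_2^{\nu-g}k(V)V^{-\nu}=C\nu^{-1}k(u_2)V^{-g}.
\]

(ii) If $u_1\leq14$, then
\[
|\cC F|\leq Cz^{-g}\int_0^1\min(1,\xi z)^\kappa\frac{d\xi}{\xi^{1+\nu}}\leq\frac C\nu z^{-g}\min(z^\kappa,z^\nu)\leq\frac Cg\psi(u_2).
\]
If $u_1>14$, only long jumps with $u_i'\leq7$ contribute, and we apply (b).
\end{proof}

\end{document}
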